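\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}{Conjecture}[section]
\newtheorem*{mthm}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OK}{\mathcal O_K}
\newcommand{\CH}{\widehat{CH}}
\newcommand{\adeg}{\widehat{\deg}}
\newcommand{\Mt}{\Vert\ \Vert}
\newcommand{\Minv}{\Vert\ \Vert^{\mathrm{inv}}}
\newcommand{\hL}{\widehat L}
\newcommand{\curv}{\operatorname{curv}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\samp}{\sigma_{\mathrm{amp}}}
\newcommand{\db}{\bar\partial}
\newcommand{\Gr}{\mathcal G}

\begin{document}

\title[The metric in the arithmetic standard conjectures]
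{The choice of the metric in the arithmetic standard conjectures, and the case of toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $X$ be an arithmetic variety of relative dimension $n$, that is, an integral regular scheme which is projective and flat over $\Z$. Let $H$ be an ample line bundle on $X$. By a metric on $H$ we mean a smooth hermitian metric $\Mt$ on $H_\C$ which is invariant under the complex conjugation $F_\infty$. We call it positive if its Chern form is a K\"ahler form. Multiplication by $\hat c_1(H,\Mt)$ is an operator $\hL$ on the real arithmetic Chow groups of \cite{GS1,GS2}. For $2p\le n+1$ we consider two statements.

\medskip
\noindent
$\mathbf A_p(X,H,\Mt)$: \ The map $\hL^{n+1-2p}:\CH^p(X)_\R\to\CH^{n+1-p}(X)_\R$ is bijective.

\smallskip
\noindent
$\mathbf H_p(X,H,\Mt)$: \ If $x\in\CH^p(X)_\R$ is nonzero and $\hL^{n+2-2p}x=0$, then $(-1)^p\adeg(x\cdot\hL^{n+1-2p}x)>0$.

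\medskip
Gillet and Soul\'e \cite{GS2} conjectured that both hold for some metric. A more precise form of the conjecture specifies the metrics. Following Zhang \cite{Z1}, we call a positive metric arithmetically ample if, for all large $m$, the module $H^0(X,H^m)$ is generated by sections of supremum norm less than $1$.

\begin{conj}[{\cite[\S5.3]{So}}]\label{conj}
If $\Mt$ is arithmetically ample, then $\mathbf A_p(X,H,\Mt)$ and $\mathbf H_p(X,H,\Mt)$ hold whenever $2p\le n+1$.
\end{conj}

For arithmetic surfaces this comes from the Hodge index theorem of Faltings \cite{F} and Hriljac \cite{H}. Moriwaki \cite{M} proved $\mathbf H_1$ in every dimension, and Yuan and Zhang \cite{YZ} extended his theorem to adelic line bundles. In higher codimension K\"unnemann \cite{K} reduced the conjecture to Arakelov Chow groups and treated projective spaces. Kresch and Tamvakis \cite{KT} treated the Grassmannian of lines with its standard metric.

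For general $X$, Takeda \cite{T} considered the rescaled metrics $\Mt_\sigma=e^\sigma\Mt$. From conjectures on the generic fiber, on vertical cycles and on the height pairing, he deduced $\mathbf A_p$ for almost all $\sigma$ and $\mathbf H_p$ for $\sigma$ sufficiently negative. This is unconditional for toric schemes, Grassmannians and flag schemes; see also K\"unnemann and Maillot \cite{KM}. The relation with Beilinson's conjectures on heights was developed further by Zhang \cite{Z3}, using local standard conjectures. Takeda's bound for $\sigma$ depends on the metric in an uncontrolled way. He pointed out the difficulty of comparing it with the bound for arithmetic ampleness.

In this paper we study how the exact bound depends on the metric. For every $X$ it is monotone and Lipschitz. For toric schemes it is never smaller than the bound for ampleness. Thus \emph{Conjecture \ref{conj} holds for all smooth projective toric schemes over rings of integers, in all codimensions, with no invariance condition on the metric}. For flag schemes the bound is at least the normalized height minus a constant, and we identify the best constant. We do not obtain Conjecture \ref{conj} for a general $X$ satisfying Takeda's hypotheses, nor for all flag schemes.

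The main tool is Theorem \ref{convex}, by which the arithmetic Hodge index form is convex along geodesics of K\"ahler metrics. For $p=0$ this is the familiar behavior of the Monge--Amp\`ere energy, and the computation is in the spirit of Berndtsson \cite{Be}. In the toric case we combine it with Kempf's idea of the optimal destabilizing direction \cite{Ke}. See \cite{Sz} for toric versions of that idea, and \cite{ST} for its formulation with convex functions on symmetric spaces. The use of invariant theory to bound heights from below goes back to Bost \cite{Bo} and Zhang \cite{Z2}.

\section{Statements of the main results}

We fix $p$ with $2p\le n+1$ and put
$$k=n+1-2p.$$
We write $\curv(x)$ for the curvature form of a class $x$, and $a(\eta)$ for the class defined by a form $\eta$. With $dd^c=\frac{i}{2\pi}\partial\db$ we have
$$\curv a(\eta)=dd^c\eta,\qquad a(\eta)\cdot x=a(\eta\curv(x)),\qquad \adeg\, a(\eta)=\frac12\int_{X(\C)}\eta ,$$
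the last formula being for $\eta$ of top degree \cite{GS1}.

Let $\Mt$ be a positive metric with Chern form $\omega$. The Arakelov Chow group $CH^p(\overline X)_\R$ consists of the classes whose curvature is harmonic for $\omega$. We use the following result throughout.

\begin{thm}[K\"unnemann \cite{K}]\label{kun}
Each of $\mathbf A_p(X,H,\Mt)$ and $\mathbf H_p(X,H,\Mt)$ is equivalent to the same statement for the Arakelov Chow groups.
\end{thm}

We put
$$\Prim(\Mt)=\{x\in CH^p(\overline X)_\R;\ \hL^{k+1}x=0\},\qquad q(x)=(-1)^p\adeg(x\cdot\hL^kx).$$
For $x\in\Prim(\Mt)$ the Lefschetz decomposition of the curvature has only two terms. Thus $\curv(x)=\beta+\omega\gamma$, where $\beta$ and $\gamma$ are harmonic and $\beta\omega^k=\gamma\omega^{k+2}=0$. By the pointwise Hodge--Riemann relations,
\begin{equation}\label{nu}
\nu=(-1)^pk\,\beta^2\omega^{k-1}+(-1)^{p-1}(k+2)\,\gamma^2\omega^{k+1}
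\end{equation}
is a nonnegative form of top degree. Here $\beta=0$ if $k=0$, and $\gamma=0$ if $p=0$. The mass $\mu(x)=\int_{X(\C)}\nu$ depends only on the cohomology class of $\curv(x)$, and it vanishes only if $\curv(x)=0$. We define
\begin{align*}
\sigma_p(\Mt)&=\inf\{q(x)/\mu(x);\ x\in\Prim(\Mt),\ \curv(x)\ne0\},\\
\samp(\Mt)&=\sup\{\sigma;\ \Mt_\sigma\text{ is arithmetically ample}\},
\end{align*}
with $\inf\emptyset=+\infty$. In particular
$$\sigma_0(\Mt)=\frac{\adeg(\hat c_1(H,\Mt)^{n+1})}{(n+1)\int_{X(\C)}\omega^n}$$
is the normalized height of $X$. Replacing $(H,\Mt)$ by its $m$-th power multiplies these numbers by $m$, and does not affect $\mathbf A_p$ or $\mathbf H_p$.

We need only the following two consequences of Takeda's hypotheses.

\medskip
\noindent
$\mathbf P_p(X,H)$: \ If $x\ne0$, $\curv(x)=0$ and $\hL^{k+1}x=0$, then $q(x)>0$.

\smallskip
\noindent
$\mathbf I_p(X,H)$: \ For each positive metric, the kernel and the cokernel of $\hL^k:CH^p(\overline X)_\R\to CH^{n+1-p}(\overline X)_\R$ have the same finite dimension.

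\medskip
The condition $\mathbf P_p$ does not involve the metric, and it is necessary for $\mathbf H_p$. The argument of \cite[\S3]{T} derives $\mathbf I_p$ from the hypotheses of part i) of the Main Theorem of that paper, and $\mathbf P_p$ from those of part ii).

Let $K$ be a number field. By a toric scheme or a flag scheme over $\OK$ we mean $X=Y\otimes_\Z\OK$, where $Y$ is either the scheme over $\Z$ attached to a smooth projective fan, or the quotient $G/P$ of a split reductive group by a parabolic subgroup. Some power of $H$ then comes from $Y$. Put $A^j=H^{2j}(Y(\C),\R)$. Since $Y$ is cellular, there are exact sequences
\begin{equation}\label{cell}
0\to A^{j-1}\to CH^j(\overline X)_\R\to A^j\to0,
\end{equation}
compatible with the Lefschetz operators (\cite[\S2]{T}, \cite{KM}). Poincar\'e duality gives $\mathbf I_p$. The hard Lefschetz theorem for $A^{p-1}$ shows that $\Prim(\Mt)\to A^p$ is injective, so $\mathbf P_p$ holds vacuously.

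For $Y=G/P$ and $H$ coming from $Y$, let $\Minv$ be a metric invariant under a maximal compact subgroup of $G(\C)$. We put
$$C_p=\sigma_0(\Minv)-\sigma_p(\Minv),$$
computed on $Y$. Our results are as follows.

\begin{mthm}
Let $H$ be an ample line bundle on an arithmetic variety $X$, and let $\Mt$ be any positive metric on $H$.

\smallskip
\noindent
{\rm i)} For every other positive metric $\Mt'$ we have
$$\sigma_p(\Mt')\ge\sigma_p(\Mt)-\sup_{X(\C)}\log(\Mt'/\Mt).$$
Assume $\mathbf P_p(X,H)$. Then $\mathbf H_p(X,H,\Mt_\sigma)$ holds for $\sigma<\sigma_p(\Mt)$ and fails for $\sigma>\sigma_p(\Mt)$. If $\mathbf I_p(X,H)$ also holds, then $\mathbf A_p(X,H,\Mt_\sigma)$ holds for all $\sigma<\sigma_p(\Mt)$. If $CH^p(X)_\R$ has finite dimension, then $\sigma_p(\Mt)>-\infty$.

\smallskip
\noindent
{\rm ii)} Let $X$ be a toric scheme over $\OK$. If $\Mt$ is arithmetically ample, then $\mathbf A_p(X,H,\Mt)$ and $\mathbf H_p(X,H,\Mt)$ hold. Hence every positive metric satisfies
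$$\sigma_p(\Mt)\ge\samp(\Mt).$$
Unless $\sigma_p=+\infty$, the infimum of $\sigma_p-\samp$ over all positive metrics is $0$.

\smallskip
\noindent
{\rm iii)} Let $X$ be a flag scheme over $\OK$, and let $H$ come from $G/P$. Then
$$\sigma_p(\Mt)\ge\sigma_0(\Mt)-C_p ,$$
with equality for $\Minv$.
\end{mthm}

{\it Remark 1}: \ The last step of the proof in \cite{T} chooses $\sigma$ for one primitive class at a time. The finiteness hypothesis in i) allows one choice for all classes. It is not needed for the other assertions.

\begin{cor}\label{flag}
In the situation of {\rm iii)} put $C=\max_pC_p$. For every number field $K$ and every positive metric of normalized height greater than $C$, the statements $\mathbf A_p$ and $\mathbf H_p$ hold for all $p$. No smaller constant has this property.
\end{cor}

{\it Proof}: \ The constant $C$ is finite by i), and the first assertion follows from i) and iii). The metric $\Minv_\sigma$ has normalized height $\sigma_0(\Minv)-\sigma$. If this is less than $C_p$, then $\sigma>\sigma_p(\Minv)$, and $\mathbf H_p$ fails. \qed

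\begin{cor}
Let $X$ be a Grassmannian of lines over $\OK$ and $H=\mathcal O(1)$. Then $\mathbf A_p$ and $\mathbf H_p$ hold for all $p$ and every positive metric whose height is at least that of the standard metric.
\end{cor}

{\it Proof}: \ By \cite{KT}, $q$ is positive definite on the finite dimensional space $\Prim(\Minv)$ over $\Z$. Hence $\sigma_p(\Minv)>0$ for all $p$, and $C<\sigma_0(\Minv)$. \qed

\medskip
{\it Remark 2}: \ Arithmetically ample metrics have positive height. So Conjecture \ref{conj} for a polarized flag scheme, for all $K$ and all metrics, would follow from the finitely many inequalities $C_p\le0$. We do not know whether these always hold.

\section{Variation of the metric}

In this section $M$ is a compact complex manifold of pure dimension $n$, not necessarily connected. We fix a closed real $(1,1)$-form $\omega$ in a K\"ahler class, and a closed real $(p,p)$-form $\alpha$ with
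$$\alpha\omega^{k+1}=0.$$
We do not assume that $\omega$ itself is positive. A potential is a smooth real function $\varphi$ such that $\omega_\varphi=\omega+dd^c\varphi$ is K\"ahler. We put
$$S_j=\sum_{a+b=j-1}\omega^a\omega_\varphi^b,\qquad\text{so that}\qquad\omega_\varphi^j-\omega^j=dd^c\varphi\cdot S_j.$$
The sign $\equiv$ denotes equality modulo $\operatorname{Im}\partial+\operatorname{Im}\db$.

\begin{lem}\label{eta}
For each potential $\varphi$ there is a real $(p-1,p-1)$-form $\eta$, unique up to $\equiv$, such that $\alpha_\varphi=\alpha+dd^c\eta$ is harmonic for $\omega_\varphi$ and
\begin{equation}\label{norm}
\eta\,\omega_\varphi^{k+1}+\varphi\,\alpha S_{k+1}\equiv0.
\end{equation}
\end{lem}

{\it Proof}: \ The $dd^c$-lemma gives $\eta$ with $\alpha_\varphi$ harmonic. Every $dd^c$-closed form is congruent to a unique harmonic form. So $\eta$ is determined, up to $\equiv$, modulo harmonic forms. Applying $dd^c$ to the left side of \eqref{norm} gives $\alpha_\varphi\omega_\varphi^{k+1}$, which is harmonic and exact, hence zero. Thus the left side is congruent to a harmonic form of type $(n-p+1,n-p+1)$. By the hard Lefschetz theorem, exactly one harmonic correction of $\eta$ removes it. \qed

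\medskip
We define
\begin{equation}\label{F}
F(\varphi)=\frac{(-1)^p}{2}\int_M\Bigl(\varphi\,\alpha^2S_k+\eta\,(\alpha+\alpha_\varphi)\,\omega_\varphi^k\Bigr).
\end{equation}
If $\omega$ is K\"ahler and $\alpha$ is harmonic, then $F(0)=0$. We write $\alpha_\varphi=\beta_\varphi+\omega_\varphi\gamma_\varphi$ for the Lefschetz decomposition, and define $\nu_\varphi\ge0$ by \eqref{nu}. The cohomology classes of $\beta_\varphi$ and $\gamma_\varphi$ do not depend on $\varphi$. Hence neither does the mass of $\nu_\varphi$.

The spaces of harmonic forms have constant dimension, so the harmonic projector and the Green operator vary smoothly along a smooth path of potentials. We may therefore choose $\eta$ smoothly along such a path.

\begin{lem}\label{first}
Along a smooth path of potentials $\varphi=\varphi_t$ we have
$$\frac{d}{dt}F(\varphi)=\frac12\int_M\dot\varphi\,\nu_\varphi .$$
In particular $F$ is nondecreasing in $\varphi$.
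\end{lem}

{\it Proof}: \ The derivative of $\varphi S_j$ is congruent to $j\dot\varphi\,\omega_\varphi^{j-1}$. Differentiating \eqref{F} and \eqref{norm} and integrating by parts, we obtain
\begin{gather*}
2(-1)^p\dot F=\int_M\bigl(k\dot\varphi\,\alpha_\varphi^2\omega_\varphi^{k-1}+2\dot\eta\,\alpha_\varphi\omega_\varphi^k\bigr),\\
\dot\eta\,\omega_\varphi^{k+1}+(k+1)\dot\varphi\,\alpha_\varphi\omega_\varphi^k\equiv0.
\end{gather*}
We have $\alpha_\varphi\omega_\varphi^k=\gamma_\varphi\omega_\varphi^{k+1}$. Multiplying the congruence by the closed form $\gamma_\varphi$ therefore gives
$$\int_M\dot\eta\,\alpha_\varphi\omega_\varphi^k=-(k+1)\int_M\dot\varphi\,\gamma_\varphi^2\omega_\varphi^{k+1}.$$
Moreover $k\alpha_\varphi^2\omega_\varphi^{k-1}=k\beta_\varphi^2\omega_\varphi^{k-1}+k\gamma_\varphi^2\omega_\varphi^{k+1}$. The formula follows. For the last assertion, join two potentials by a segment. \qed

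\medskip
Put $\kappa=i/2\pi$. Given a path of potentials, let $V$ be the vector field of type $(1,0)$ with $\iota_V\omega_\varphi=\kappa\db\dot\varphi$, and write $|\partial\dot\varphi|^2=V(\dot\varphi)$. The path is a subgeodesic if
$$\ddot\varphi\ge|\partial\dot\varphi|^2.$$
Equivalently, $\omega+dd^c\varphi$ is semipositive on the product of $M$ with a strip, where $t=z+\bar z$ and $z$ is the coordinate of the strip.

\begin{thm}\label{convex}
The function $F(\varphi_t)$ is convex along every smooth subgeodesic.
\end{thm}

{\it Proof}: \ In this proof we write $\omega$ for $\omega_{\varphi_t}$, and $v=\dot\varphi$. Let $\beta=\beta_t$ be the harmonic representative of a fixed real primitive class of type $(j,j)$, and put $r=n+1-2j\ge1$. By Lemma \ref{first} it suffices to show that
$$I(t)=(-1)^j\int_Mv\,\beta^2\omega^{r-1}$$
is nondecreasing. Write $\dot\beta=dd^c\psi$ with $\psi$ real, and put
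$$w=\iota_V\beta,\qquad \xi=w-\kappa\db\psi .$$
These are forms of type $(j-1,j)$. Contracting the identity $\beta\omega^r=0$ with $V$ gives
\begin{equation}\label{w}
w\,\omega^r=-r\kappa\,\db v\wedge\beta\omega^{r-1}.
\end{equation}
Hence $w\omega^{r+1}=0$, that is, $w$ is primitive. Differentiating $\beta\omega^r=0$ in $t$ and comparing with \eqref{w}, we find
\begin{equation}\label{xi}
\partial\xi\wedge\omega^r=0.
\end{equation}

By Stokes' theorem,
\begin{align*}
(-1)^j\dot I=\int_M\dot v\,\beta^2\omega^{r-1}&-(r-1)\kappa\int_M\partial v\wedge\db v\wedge\beta^2\omega^{r-2}\\
&-2\kappa\int_M\partial v\wedge\db\psi\wedge\beta\omega^{r-1}.
\end{align*}
The form $\partial v\wedge\beta^2\omega^{r-1}$ vanishes for reasons of degree. Contracting it with $V$ gives
$$|\partial v|^2\beta^2\omega^{r-1}=2\,\partial v\wedge w\wedge\beta\omega^{r-1}+(r-1)\kappa\,\partial v\wedge\db v\wedge\beta^2\omega^{r-2}.$$
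Therefore
$$(-1)^j\dot I=\int_M(\dot v-|\partial v|^2)\beta^2\omega^{r-1}+2\int_M\partial v\wedge\xi\wedge\beta\omega^{r-1}.$$
Consider the hermitian form $\langle a,b\rangle=(-1)^ji\int_Ma\wedge\bar b\wedge\omega^r$ on forms of type $(j-1,j)$. The conjugate of \eqref{w} is $\bar w\,\omega^r=r\kappa\,\partial v\wedge\beta\omega^{r-1}$. So the last formula becomes
\begin{equation}\label{second}
\dot I=\int_M(\ddot\varphi-|\partial\dot\varphi|^2)\,(-1)^j\beta^2\omega^{r-1}+\frac{4\pi}{r}\langle\xi,w\rangle .
\end{equation}
The first term is nonnegative. It remains to show that $\langle\xi,w\rangle\ge0$.

Let $\Gr$ be the Green operator of the $\db$-Laplacian, and put
$$\xi'=w-\db\Gr\db^*w .$$
On primitive forms of type $(j-1,j)$, the Hodge star is a constant multiple of multiplication by $\omega^r$. By \eqref{w} the form $w\omega^r$ is $\db$-closed, so $\partial^*w=0$. The K\"ahler identities now give
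$$\Lambda\db\db^*w=\db\db^*\Lambda w-i\partial^*\db^*w=0 .$$
Since $\Gr$ commutes with $\Lambda$ and $\db$, the form $\xi'$ is primitive. It also satisfies $\db^*\xi'=0$, and hence $\partial\xi'\wedge\omega^r=0$.

By this equation, \eqref{xi} and Stokes' theorem, both $\xi$ and $\xi'$ are orthogonal to all $\db$-exact forms with respect to $\langle\ ,\ \rangle$. The forms $w$, $\xi$ and $\xi'$ differ by $\db$-exact forms. Hence
$$\langle\xi,w\rangle=\langle\xi,\xi'\rangle=\langle\xi',\xi'\rangle .$$
This is nonnegative by the pointwise Hodge--Riemann relations, because $\xi'$ is primitive. \qed

\medskip
We shall also pull metrics back by ramified maps. The next lemma deals with the resulting loss of positivity.

\begin{lem}\label{limit}
Let $f:M\to M$ be holomorphic. Let $\omega_1$ be a K\"ahler form, and let $\alpha_1$ be a real $\omega_1$-harmonic $(p,p)$-form with $\alpha_1\omega_1^{k+1}=0$. Suppose that $\omega$ and $\alpha$ are positive constant multiples of $f^*\omega_1$ and $f^*\alpha_1$. Then for every potential $\varphi$ we have $F(\epsilon\varphi)\to0$ as $\epsilon\to0^+$.
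\end{lem}

{\it Proof}: \ Let $0<\epsilon\le\frac12$. The form $\omega_\epsilon=(1-\epsilon)\omega+\epsilon\omega_\varphi$ is K\"ahler, and its volume does not depend on $\epsilon$. All norms and operators below refer to $\omega_\epsilon$. The forms $S_j$, $\eta$, $\alpha_\epsilon$ and $\gamma_\epsilon$ are those attached to $\epsilon\varphi$. The letter $C$ denotes constants independent of $\epsilon$.

Pulling back the Lefschetz decomposition of $\alpha_1$, we write $\alpha=\beta+\omega\gamma$ with $\beta,\gamma$ closed and $\beta\omega^k=\gamma\omega^{k+2}=0$. Since $\omega_\epsilon\ge\omega/2$, the differential of $f:(M,\omega_\epsilon)\to(M,\omega_1)$ is uniformly bounded. So the pointwise norms of $\omega$, $\beta$, $\gamma$ and $S_j$ are at most $C$. Since $\omega_\epsilon\ge\epsilon\omega_\varphi$, the pointwise norm of $\epsilon\db\varphi$ is at most $C\sqrt\epsilon$. We have
$$2(-1)^pF(\epsilon\varphi)=\epsilon\int_M\varphi\alpha^2S_k+2\int_M\eta\,\alpha_\epsilon\omega_\epsilon^k-\int_M\eta\,dd^c\eta\;\omega_\epsilon^k .$$
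The first term is $O(\epsilon)$. By \eqref{norm} the second equals $-2\epsilon\int_M\varphi\alpha S_{k+1}\gamma_\epsilon$. This is also $O(\epsilon)$, because the $L^2$-norm of the primitive harmonic form $\gamma_\epsilon$ is determined by its class.

For the third term we use the seminorm $[u]=\Vert\Gr^{1/2}u\Vert_{L^2}$. Recall that $\Gr$ commutes with $\partial$, $\db$, $*$, $\Lambda$ and multiplication by $\omega_\epsilon$. The operators $\partial\Gr^{1/2}$ and $\db\Gr^{1/2}$ have norm at most $1$. If $u$ is a closed $(j,j)$-form with harmonic part $u_h$, the K\"ahler identities give
\begin{equation}\label{green}
u-u_h=-i\partial\db\Gr\Lambda u,\qquad\text{hence}\qquad[u]\le[\Lambda u].
\end{equation}
The third term depends only on $dd^c\eta=\alpha_\epsilon-\alpha$. By \eqref{green} we may compute it with $2\pi\Gr\Lambda\alpha$ in place of $\eta$. So its absolute value is at most $C[\alpha]^2$.

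Let $u$ be $\beta$ or $\gamma$, of type $(j,j)$, and put $r=n+1-2j$. Then $u\omega^r=0$, so
$$u\,\omega_\epsilon^r=\kappa\,\partial(\epsilon\db\varphi\wedge uS_r),\qquad[u\,\omega_\epsilon^r]\le C\sqrt\epsilon .$$
On $(j,j)$-forms at a point, $\Lambda$ and multiplication by $\omega_\epsilon^r$ have the same kernel. Hence $|\Lambda u'|\le C|u'\omega_\epsilon^r|$ for every such form $u'$, with $C$ depending only on $n$. Applying this to $u'=\Gr^{1/2}u$ and using \eqref{green}, we get $[u]\le C\sqrt\epsilon$. Finally
$$\alpha=\beta+\omega_\epsilon\gamma-\kappa\,\partial(\epsilon\db\varphi\wedge\gamma),$$
so $[\alpha]\le C\sqrt\epsilon$. Thus $F(\epsilon\varphi)=O(\epsilon)$. \qed

\section{Proof of the main theorem}

We first translate Section 3 into arithmetic terms. Let $\Mt$ be a metric with Chern form $\omega$, not necessarily positive. Let $x\in\CH^p(X)_\R$ satisfy $\hL^{k+1}x=0$. We apply Section 3 to $M=X(\C)$ and $\alpha=\curv(x)$.

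Let $\Mt'=e^{-\varphi/2}\Mt$ be a positive metric. Its arithmetic Chern class is $\hat c_1(H,\Mt)+a(\varphi)$, and the $j$-th power of this class is $\hat c_1(H,\Mt)^j+a(\varphi S_j)$. By uniqueness, the form $\eta$ of Lemma \ref{eta} satisfies $F_\infty^*\eta\equiv(-1)^{p-1}\eta$. So we may put
$$x_\varphi=x+a(\eta).$$
Expanding the products and using \eqref{norm} and \eqref{F}, we obtain
\begin{equation}\label{transport}
x_\varphi\in\Prim(\Mt'),\qquad q'(x_\varphi)=q(x)+F(\varphi),
\end{equation}
where $q'$ is the quadratic form of $\Mt'$.

Suppose that $\Mt$ is positive too. Then $x\mapsto x_\varphi$ is a bijection from $\Prim(\Mt)$ to $\Prim(\Mt')$. Indeed, the left side of \eqref{norm} is congruent to $\eta\,\omega^{k+1}+\varphi\,\alpha_\varphi S_{k+1}$. Hence the construction with the two metrics exchanged uses $-\eta$, and gives the inverse map. This bijection preserves the cohomology class of the curvature, and so it preserves $\mu$.

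\subsection*{Proof of i)}
Lemma \ref{first}, applied to the path $t\varphi$, gives
$$F(\varphi)\ge\tfrac12\mu(x)\inf\varphi ,$$
with equality if $\varphi$ is constant. With \eqref{transport} this proves the first inequality.

Now take $\varphi=-2\sigma$. By Theorem \ref{kun}, $\mathbf H_p(X,H,\Mt_\sigma)$ holds if and only if $q(x)-\sigma\mu(x)>0$ for every nonzero $x\in\Prim(\Mt)$. Under $\mathbf P_p$ this is true for $\sigma<\sigma_p(\Mt)$ and false for $\sigma>\sigma_p(\Mt)$. When $\mathbf H_p$ holds, $\hL^k$ is injective, because an element of its kernel is primitive and has $q=0$. Then $\mathbf I_p$ and Theorem \ref{kun} give $\mathbf A_p$.

If $CH^p(X)_\R$ has finite dimension, so has $\Prim(\Mt)$. The quadratic form $\mu$ is nonnegative, and $q$ is positive definite on its null space. By compactness of the unit sphere, $q+c\mu$ is positive definite for some $c$. Hence $\sigma_p(\Mt)\ge-c$. \qed

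\subsection*{Proof of ii)}
We begin with a statement on convex functions. Let $\mathcal P$ be the space of positive definite hermitian $N\times N$ matrices. It is a complete simply connected manifold of nonpositive curvature. Its geodesics are the curves $t\mapsto ge^{tD}g^*$ with $g\in GL_N(\C)$ and $D$ real diagonal. For $J\subset\{1,\dots,N\}$ we write $B_J$ for the principal submatrix of $B$ indexed by $J$. Let $\Gamma$ be a group of unitary diagonal matrices whose $N$ diagonal entries are distinct characters of $\Gamma$.

\begin{prop}\label{kempf}
Let $\Phi:\mathcal P\to\R$ have the following properties.
\begin{enumerate}
\item[(a)] $\Phi$ is convex along geodesics.
\item[(b)] $\Phi(B)\le\Phi(B')$ if $B\le B'$. There is a constant $\mu_0>0$ such that $\Phi(e^bB)=\Phi(B)+\mu_0b$ for $b\in\R$.
\item[(c)] $\Phi(gBg^*)=\Phi(B)$ for $g\in\Gamma$.
\item[(d)] $\Phi(B^\ell)\le\ell\,\Phi(B)$ for diagonal $B$ and all integers $\ell\ge1$.
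\end{enumerate}
Then there are subsets $J_1,\dots,J_s$ and numbers $c_1,\dots,c_s\ge0$ such that
$$\Phi(B)\ge\sum_{i=1}^sc_i\log\det B_{J_i}\qquad\text{for all }B\in\mathcal P.$$
\end{prop}

{\it Proof}: \ By (b), $\Phi$ is continuous. The function $h(\theta)=\Phi(\diag(e^{\theta_1},\dots,e^{\theta_N}))$ on $\R^N$ is convex, nondecreasing and Lipschitz. So $h_\infty(\theta)=\lim_{t\to\infty}h(t\theta)/t$ is the support function of a compact convex set $\Pi\subset\R_{\ge0}^N$. By (d) we have $h\ge h_\infty$.

Let $\lambda$ be the point of $\Pi$ nearest to the origin. Then $\lambda'\cdot\lambda\ge|\lambda|^2$ for all $\lambda'\in\Pi$. Therefore
\begin{equation}\label{lambda}
h(\theta)\ge\lambda\cdot\theta\quad(\theta\in\R^N),\qquad h_\infty(-\lambda)=-|\lambda|^2 .
\end{equation}
We renumber so that the coordinates of $\lambda$ are nonincreasing. Let $l_1>\dots>l_s\ge0$ be their distinct values, taken on the consecutive blocks $I_1,\dots,I_s$.

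Suppose first that $B$ is block diagonal. We claim that
\begin{equation}\label{block}
\Phi(B)\ge\sum_il_i\log\det B_{I_i}.
\end{equation}
Consider the block diagonal matrices $B''\in\mathcal P$ which have the same block determinants as $B$ and satisfy $\Phi(B'')\le\Phi(B)$. They form a nonempty closed geodesically convex set, stable under $\Gamma$. Its point nearest to the identity is unique. That point is therefore fixed by $\Gamma$, and so it is diagonal. Applying \eqref{lambda} to it gives \eqref{block}.

For general $B$ we write $B=RB'R^*$. Here $B'$ is block diagonal, and $R$ is block lower triangular with identity blocks on the diagonal. Put $D=\diag(\lambda)$, which commutes with $B'$, and
$$B'_t=e^{-tD}B',\qquad B_t=RB'_tR^*.$$
Then $B_t$ is a geodesic starting at $B$. We have
$$B_t=e^{-tD/2}R_tB'R_t^*e^{-tD/2},\qquad R_t=e^{tD/2}Re^{-tD/2},$$
and $R_t$ tends to the identity as $t\to\infty$. By (b) it follows that $\Phi(B_t)-\Phi(B'_t)\to0$. Also by (b), $\Phi(B'_t)-h(-t\lambda)$ is bounded.

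In view of \eqref{lambda}, the convex function $\Phi(B_t)+t|\lambda|^2$ is $o(t)$ as $t\to\infty$. Hence it is nonincreasing. Applying \eqref{block} to $B'_t$, we obtain
$$\Phi(B)\ge\liminf_{t\to\infty}\bigl(\Phi(B'_t)+t|\lambda|^2\bigr)\ge\sum_il_i\log\det B'_{I_i}.$$
Put $J_i=I_1\cup\dots\cup I_i$ and $l_{s+1}=0$. Since $\det B_{J_i}=\det B'_{I_1}\cdots\det B'_{I_i}$, the last sum equals $\sum_i(l_i-l_{i+1})\log\det B_{J_i}$. \qed

\medskip
Now let $X=Y\otimes\OK$ be toric, and let $\Mt$ be arithmetically ample. For large $m$, the module $H^0(X,H^m)$ is generated by finitely many sections of norm at most some $e^{-\delta}<1$, and their $j$-fold products generate $H^0(X,H^{mj})$. The rank of the latter module grows polynomially in $j$. After replacing $H$ by a power, we may therefore assume the following.
\begin{itemize}
\item $H$ is defined by a very ample toric divisor on $Y$. Thus $H^0(X,H)$ is free over $\OK$, with a basis of distinct characters $\chi_1,\dots,\chi_N$ of the torus.
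\item There are $s_1,\dots,s_N\in H^0(X,H)$, linearly independent over $K$, with $\sum_i\Vert s_i\Vert^2<1$ on $X(\C)$.
\end{itemize}

The manifold $X(\C)$ consists of copies of $Y(\C)$, indexed by the embeddings $\tau:K\to\C$. We view sections of $H$ as Laurent polynomials. A metric on $H$ over $Y(\C)$ is then described by a weight $\phi$ on the open torus, with $\Vert s\Vert^2=|s|^2e^{-\phi}$. For $B\in\mathcal P$ the weight
$$\phi_B=\log\sum_{a,b}B_{ab}\chi_a\bar\chi_b$$
defines a metric with positive curvature. We write $\phi_1$ for the weight attached to the identity matrix.

Fix a nonzero $x\in\Prim(\Mt)$, and let $c\in A^p$ be its class. By \eqref{cell} and \eqref{transport}, every positive metric has exactly one primitive element of class $c$, and $c\ne0$. Denote the value of the quadratic form on that element by $q_c((\phi_\tau)_\tau)$, where $\phi_\tau$ are the weights of the metric. We write $q_c(\phi)$ when all $\phi_\tau$ equal $\phi$.

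Let $F$ be the functional \eqref{F} on $Y(\C)$, for the Chern form of $\phi_1$ and the harmonic form in $c$. Put
$$\Psi(\phi)=\frac{q_c(\phi_1)}{[K:\Q]}+F(\phi-\phi_1).$$
Then \eqref{transport} gives
\begin{equation}\label{sum}
q_c((\phi_\tau)_\tau)=\sum_\tau\Psi(\phi_\tau).
\end{equation}

We check the hypotheses of Proposition \ref{kempf} for $\Phi(B)=\Psi(\phi_B)$, with $\Gamma$ the image of the compact torus under $(\chi_1,\dots,\chi_N)$. Along a geodesic of $\mathcal P$ the weight has the form $\log\sum_ie^{td_i}|u_i|^2$, where the $u_i$ form a basis of sections. This is a subgeodesic, so (a) follows from Theorem \ref{convex}. Property (b) follows from Lemma \ref{first}, since $c\ne0$. The compact torus preserves $\phi_1$ and the harmonic form in $c$, which gives (c).

For (d), let $f:X\to X$ extend the $\ell$-th power map of the torus. It has degree $\ell^n$, it satisfies $f^*H=H^\ell$, and it acts on $A^p$ by $\ell^p$. We have $\adeg f^*z=\ell^n\adeg z$ for $z\in\CH^{n+1}(X)_\R$, because by \eqref{cell} every such $z$ is of the form $a(\eta)$.

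Let $B$ be diagonal. Let $y$ be the primitive element of class $c$ for the weight $\phi_{B^\ell}$, and let $\hat l$ be the arithmetic Chern class of that weight. The class $\ell^{-1}f^*\hat l$ is the arithmetic Chern class of $H$ with the smooth semipositive weight
$$\phi'=\frac1\ell\,\phi_{B^\ell}\circ f=\frac1\ell\log\sum_a\bigl(B_{aa}|\chi_a|^2\bigr)^\ell\le\phi_B .$$
The element $y'=\ell^{-p}f^*y$ has class $c$ and is killed by $(\ell^{-1}f^*\hat l)^{k+1}$. Since $n-2p-k=-1$, we have
$$(-1)^p\adeg\bigl(y'^{\,2}(\ell^{-1}f^*\hat l)^k\bigr)=\ell^{-1}q_c(\phi_{B^\ell}).$$
Put $\varphi=\phi_B-\phi'\ge0$. We apply \eqref{transport} with $\phi'$ and $y'$ as the starting data, and then Lemma \ref{limit}. This gives
\begin{equation}\label{scale}
\lim_{\epsilon\to0^+}q_c(\phi'+\epsilon\varphi)=\ell^{-1}q_c(\phi_{B^\ell}).
\end{equation}
By Lemma \ref{first}, $q_c(\phi_B)\ge q_c(\phi'+\epsilon\varphi)$ for $0<\epsilon\le1$. Hence $q_c(\phi_B)\ge\ell^{-1}q_c(\phi_{B^\ell})$. By \eqref{sum} this is (d).

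We now use the small sections. Write $s_i=\sum_aA_{ai}\chi_a$. The matrix $A$ has entries in $\OK$ and nonzero determinant. Put $B_\tau=\tau(A)\tau(A)^*$. The inequality $\sum\Vert s_i\Vert^2<1$ says that the weights of $\Mt$ satisfy $\phi_\tau>\phi_{B_\tau}$ everywhere. By \eqref{sum}, Lemma \ref{first} and Proposition \ref{kempf},
$$q(x)>\sum_\tau\Phi(B_\tau)\ge\sum_ic_i\sum_\tau\log\det(B_\tau)_{J_i}.$$
The sets $J_i$ and the numbers $c_i$ do not depend on $\tau$. The rows of $A$ indexed by $J_i$ are linearly independent, so they have a nonzero maximal minor $d_i\in\OK$. The Cauchy--Binet formula gives $\det(B_\tau)_{J_i}\ge|\tau(d_i)|^2$. Hence
$$\sum_\tau\log\det(B_\tau)_{J_i}\ge2\log|N_{K/\Q}(d_i)|\ge0 ,$$
and $q(x)>0$.

By Theorem \ref{kun} this proves $\mathbf H_p(X,H,\Mt)$. The statement $\mathbf A_p(X,H,\Mt)$ follows from $\mathbf I_p$, as in the proof of i). Applying this to the metrics $\Mt_\sigma$ and using i), we get $\sigma_p\ge\samp$ for every positive metric.

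Finally suppose that $\sigma_p<+\infty$, so that a nonzero class $c$ as above exists. Take for $B$ the identity matrix. The positive weights $\phi'+\epsilon\varphi$ are at least $\max_a\log|\chi_a|^2$. So all monomial sections of all powers of $H$ have norm at most $1$, and $\samp\ge0$ for these metrics. By \eqref{scale}, $q_c(\phi'+\epsilon\varphi)$ is as small as we like when $\ell$ is large and $\epsilon$ is small. The mass $\mu$ of the class $c$ stays fixed. Hence the infimum of $\sigma_p-\samp$ is $0$. \qed

\subsection*{Proof of iii)}
By \eqref{cell}, base change from $\Z$ to $\OK$ identifies the primitive spaces of $\Minv$. It multiplies both $q$ and $\mu$ by $[K:\Q]$. So the numbers $\sigma_p(\Minv)$ do not depend on $K$, and equality holds for $\Minv$.

Let $\omega$ be the Chern form of $\Minv$, and write $\Mt=e^{-\varphi/2}\Minv$. Take a nonzero $x\in\Prim(\Minv)$, with functional $F$. Let $E$ be the functional \eqref{F} for $p=0$ and $\alpha=1$, and put $\mu(1)=(n+1)\int_{X(\C)}\omega^n$. By \eqref{transport},
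$$\sigma_0(\Mt)=\sigma_0(\Minv)+E(\varphi)/\mu(1).$$
Harmonic forms for $\omega$ are invariant under a connected compact group which acts transitively on $Y(\C)$. So the form $\nu$ of $x$ is a constant multiple of $\omega^n$ on each component of $X(\C)$. The constant is the same on all components, since $x$ has the same class on each. Thus
\begin{equation}\label{const}
\nu/\mu(x)=(n+1)\,\omega^n/\mu(1).
\end{equation}

By a theorem of Chen \cite{C}, for each $\epsilon>0$ there is a smooth path of potentials $\varphi_t$, $0\le t\le1$, from $0$ to $\varphi$, such that
$$(\ddot\varphi-|\partial\dot\varphi|^2)\,\omega_{\varphi_t}^n=\epsilon\,\omega^n .$$
Along this path $F$ is convex by Theorem \ref{convex}. Formula \eqref{second} with $j=0$ shows that $\ddot E=\epsilon\mu(1)/2$. With Lemma \ref{first} and \eqref{const} we obtain
$$\frac{F(\varphi)}{\mu(x)}\ge\frac{\dot F|_{t=0}}{\mu(x)}=\frac{\dot E|_{t=0}}{\mu(1)}=\frac{E(\varphi)}{\mu(1)}-\frac\epsilon4 .$$
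Letting $\epsilon\to0$ and using \eqref{transport}, we find
$$\frac{q'(x_\varphi)}{\mu(x_\varphi)}\ge\frac{q(x)}{\mu(x)}+\sigma_0(\Mt)-\sigma_0(\Minv),$$
where $q'$ is the quadratic form of $\Mt$. Taking the infimum over $x$ proves iii). \qed

\end{document}
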